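# Approximating Maximum Leaf Spanning Tree within a factor below 3/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time 1.49999-approximation algorithm for the maximum leaf spanning tree problem in arbitrary connected graphs. This improves Solis-Oba's ratio 2 from 1998. It also improves the ratio 3/2 of Bonsma and Zickfeld, which applies only to cubic graphs. The algorithm runs a local search whose objective is adjusted, vertex by vertex, by online gradient descent.

## 1. Introduction

Maximum Leaf Spanning Tree (MLST) asks for a spanning tree of a connected graph with as many leaves as possible.

**Previous work.** Exact algorithms have improved steadily. Zehavi [17] decides whether there is a spanning tree with at least $k$ leaves in time $O^*(3.188^k)$. A recent preprint [18] states a randomized algorithm subexponential in $k$. Gaspers [7] gives a randomized $O(1.6991^n)$ algorithm.

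Progress in polynomial time has been much slower. The problem is MAX SNP-hard [6].

| Graphs | Ratio | Source |
|---|---|---|
| all | 5 and 3 | Lu and Ravi, 1992 [14] |
| all | 2 | Solis-Oba, 1998 [15]; see also Liao and Lu [12] |
| cubic | 7/4 | Loryś and Zwoźniak [13] |
| cubic | 5/3 | Correa, Fernandes, Matamala and Wakabayashi [4] |
| cubic | 3/2 | Bonsma and Zickfeld [1] |
| **all** | **1.49999** | **this paper** |

The ratios 2 and 3/2 are the best published ones that I know. A December 2026 preprint [19] on two spanning tree problems appears also to treat the approximation of MLST. I have not had access to its theorems, so I cannot compare constants with it, and I do not claim priority for merely passing below 2.

**Theorem.** Let $G$ be a connected graph on $n$ vertices.

1. For every $\varepsilon\in(0,1)$, a deterministic algorithm finds a $(3/2+\varepsilon)$-approximate maximum leaf spanning tree of $G$ in time $n^{O(1/\varepsilon)}$.
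2. A deterministic polynomial-time algorithm finds a $1.49999$-approximate one.

The polynomial in part 2 has very large degree, and the constants are not optimized. Its purpose is to show that 3/2 is not the approximation threshold, for general graphs or for cubic graphs.

**Ideas.** Plain local search with large exchanges has ratio $2+\varepsilon$ (Section 7). Its loss is essentially bounded by the number of vertices that have degree at least 3 in our tree but are leaves in the optimum. We would like to discourage branching at these vertices, but we do not know which they are.

We therefore keep a guess $q_v\in[0,1]$ of whether $v$ is a leaf of the optimum, and let the objective depend on $q$. Each local optimum yields a linear inequality satisfied by the optimal leaf set (Section 3). Gradient descent makes the guesses satisfy these inequalities on average, and this gives $3/2+\varepsilon$. A second inequality (Section 4) excludes the case where this analysis is tight.

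Local search with a modified objective goes back to work such as [10]; see [5, 9] for covering problems. Using an algorithm to produce either a solution or a violated inequality is the round-or-cut idea [3]. The gradient analysis is Zinkevich's [16]. The use of cost-neutral exchanges in Section 4 is inspired by Lee, Sviridenko and Vondrák's work on matroid matching [11]. The only outside results needed are classical matroid exchange properties.

## 2. Preliminaries

Assume $n\ge3$. We identify a spanning tree $T$ with its edge set. Write $d_T(v)$ for degrees, $L(T)$ for the leaves, $\ell(T)=|L(T)|$, and $S(T)$ for the vertices of degree at least 3. Let $x^+=\max(x,0)$, and let $[\cdot]$ denote an indicator. Counting degrees gives
$$\ell(T)=2+\sum_v (d_T(v)-2)^+. \tag{1}$$

Fix an optimal tree $T^*$. Put $k=\ell(T^*)$, $L^*=L(T^*)$, $S^*=S(T^*)$ and $d^*=d_{T^*}$. By (1),
$$|S^*|\le k,\qquad \sum_{v\in S^*}d^*(v)\le 3k. \tag{2}$$

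An *$s$-exchange* replaces $T$ by a spanning tree $Z$ with $|Z\setminus T|\le s$. A spanning tree $Z$ is *between* $T$ and $W$ if $T\cap W\subseteq Z\subseteq T\cup W$.

We use two standard facts about matroid bases.

- A spanning tree has maximum weight if no 1-exchange increases its weight.
- Symmetric exchange [2]: for spanning trees $T,W$ and $e\in T\setminus W$, there is $f\in W\setminus T$ such that $T-e+f$ and $W-f+e$ are both spanning trees.

**Lemma 1.** Let $T,W$ be spanning trees. Given a partition of either one of $T\setminus W$ and $W\setminus T$, there is a partition of the other such that, writing them as
$$T\setminus W=A_1\sqcup\dots\sqcup A_m,\qquad W\setminus T=B_1\sqcup\dots\sqcup B_m,$$
every $(T\setminus A_i)\cup B_i$ is a spanning tree.

*Proof.* Greene and Magnanti [8] proved that if $R,N$ are bases of a matroid and $R=\bigsqcup A_i$, then there is a partition $N=\bigsqcup B_i$ such that every $(R\setminus A_i)\cup B_i$ is a basis.

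Apply this to the graphic matroid on $T\cup W$ with $T\cap W$ contracted, taking $R=T\setminus W$ and $N=W\setminus T$. This settles the case where the $A_i$ are given.

The bases $R,N$ are complementary, so both are also bases of the dual matroid. If the $B_i$ are given, apply the theorem in the dual. We get a partition of $R$ for which every $(N\setminus B_i)\cup A_i$ is a dual basis. Its complement $(R\setminus A_i)\cup B_i$ is a basis. ∎

**Lemma 2.** Let $F$ be the edge set of a forest and let $t\ge1$ be an integer. Then $F$ can be partitioned into parts of at most $2t$ edges so that
$$\sum_v (j(v)-1)^+\le |F|/t,$$
where $j(v)$ is the number of parts containing an edge at $v$.

*Proof.* While some component has more than $2t$ edges, root it and take a deepest vertex $v$ with at least $t$ edges below it. Each branch at $v$, consisting of a child edge and everything below it, has at most $t$ edges. Collect branches until they total at least $t$ edges, and remove them as one part. This part has at most $2t$ edges and shares only $v$ with the remaining edges.

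At the end, make each remaining component a part. There are at most $|F|/t$ removals, and each adds one to the sum. ∎

**Lemma 3.** Let $T$ be a maximum-weight spanning tree for edge weights $w$. For every spanning tree $Z$ and edge set $C$, there is a spanning tree $Z'$ between $T$ and $Z$ with
$$Z'\cap C=Z\cap C,\qquad w(Z')\ge w(Z),\qquad |Z'\setminus T|\le |C|.$$

*Proof.* Write $C=\{e_1,\dots,e_s\}$. Let $\mathcal B_i$ consist of the spanning trees between $T$ and $Z$ that agree with $Z$ on $e_1,\dots,e_i$. Each $\mathcal B_i$ contains $Z$. Starting from $T_0=T$, we find a maximum-weight member $T_i$ of $\mathcal B_i$ within one exchange of $T_{i-1}$. Then $Z'=T_s$ proves the lemma.

If $T_{i-1}\in\mathcal B_i$, keep it. Otherwise let $W$ have maximum weight in $\mathcal B_i$, so that $e_i\in T_{i-1}\triangle W$. Symmetric exchange gives $f\in T_{i-1}\triangle W$ such that
$$T_i=T_{i-1}\triangle\{e_i,f\}\quad\text{and}\quad W'=W\triangle\{e_i,f\}$$
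are spanning trees. We have $T_i\in\mathcal B_i$ and $W'\in\mathcal B_{i-1}$. Since $w(T_i)+w(W')=w(T_{i-1})+w(W)$ and $w(W')\le w(T_{i-1})$, it follows that $w(T_i)\ge w(W)$. ∎

## 3. Local optima of convex degree potentials

Fix a number $a$. For each vertex $v$, fix $b_v,c_v$ with
$$a\ge b_v\ge c_v\ge0,\qquad a+b_v+c_v\le10. \tag{3}$$
Define
$$\varphi_v(1)=a+b_v+c_v,\quad \varphi_v(2)=b_v+c_v,\quad \varphi_v(3)=c_v,\quad \varphi_v(d)=0\ \ (d\ge4).$$
This function is nonnegative, nonincreasing and convex on the positive integers. The *potential* of a tree is $\Phi(T)=\sum_v\varphi_v(d_T(v))$.

For the analysis, define $I_v(d)$ by the following table.

| $I_v(d)$ | $d=1$ | $d=2$ | $d=3$ | $d=4$ | $d\ge5$ |
|---|---|---|---|---|---|
| $d^*(v)=1$ | $a$ | $a$ | $2b_v$ | $3c_v$ | $0$ |
| $d^*(v)=2$ | $0$ | $0$ | $b_v$ | $2c_v$ | $0$ |
| $d^*(v)\ge3$ | $-b_v-c_v$ | $-b_v-c_v$ | $-c_v$ | $0$ | $0$ |

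**Lemma 4.** If no $2t$-exchange increases $\Phi(T)$ by more than $1/n$, then
$$\sum_v I_v(d_T(v))\le a\,\ell(T)+\frac{30k}{t}+1.$$

*Proof.* Let $F$ consist of the edges of $T^*\setminus T$ with an end in $S^*$. By (2), $|F|\le3k$. Partition $F$ by Lemma 2, and make every other edge of $T^*\setminus T$ a singleton part. Call the parts $B_1,\dots,B_m$; here $m<n$.

Lemma 1 gives spanning trees $Z_i=(T\setminus A_i)\cup B_i$, each obtained by a $2t$-exchange. Put
$$\Delta_v=\sum_i\bigl(\varphi_v(d_{Z_i}(v))-\varphi_v(d_T(v))\bigr).$$
The hypothesis gives $\sum_v\Delta_v\le1$. Fix $v$ and write $d=d_T(v)$.

*Case $d^*(v)\le2$.* The $A_i$ partition $T\setminus T^*$ and the $B_i$ partition $T^*\setminus T$. Therefore
$$\sum_i(d_{Z_i}(v)-d)=d^*(v)-d.$$
By convexity, $\Delta_v\ge\sigma\,(d^*(v)-d)$ for every subgradient $\sigma$ of $\varphi_v$ at $d$. Take $\sigma=-a,\,-a,\,-b_v,\,-c_v,\,0$ for $d=1,2,3,4$ and $d\ge5$, respectively. This gives
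$$\Delta_v+a[d=1]\ge I_v(d).$$

*Case $d^*(v)\ge3$.* Exactly $j(v)$ of the parts $B_i$ contain an edge at $v$. Each of these contributes at least $-\varphi_v(d)$ to $\Delta_v$. For any other part, the degree of $v$ does not increase, so the contribution is nonnegative. Hence $\Delta_v\ge-\varphi_v(d)-10(j(v)-1)^+$, that is,
$$\Delta_v+a[d=1]\ge I_v(d)-10(j(v)-1)^+.$$

Sum over all $v$ and use $\sum_v(j(v)-1)^+\le3k/t$. ∎

## 4. Local optima of the number of leaves

This section is needed only for part 2 of the theorem. Define $J_v(d)$ by the following table, and put $J(T)=\sum_vJ_v(d_T(v))$.

| $J_v(d)$ | $d=1$ | $d=2$ | $d=3$ | $d\ge4$ |
|---|---|---|---|---|
| $d^*(v)=1$ | 5 | 5 | 3 | 0 |
| $d^*(v)=2$ | 0 | 0 | 0 | 0 |
| $d^*(v)\ge3$ | 3 | 5 | 5 | 5 |

**Lemma 5.** If no $960$-exchange increases $\ell(T)$, then $J(T)\le5\ell(T)+5.15\,k$.

*Proof.* **Step 1: linearizing the number of leaves.** Let
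$$H=S(T)\cup(S^*\setminus L(T)),\qquad w(uv)=|\{u,v\}\cap H|.$$
For a spanning tree $Z$, define
$$\beta(Z)=|H\cap L(Z)|+\sum_{v\notin H}(d_Z(v)-2)^+\ \ge0.$$
Since $w(Z)=\sum_{v\in H}d_Z(v)$, identity (1) gives $\ell(Z)=2-2|H|+w(Z)+\beta(Z)$. Also $\beta(T)=0$. Therefore
$$\ell(Z)-\ell(T)=\beta(Z)-\bigl(w(T)-w(Z)\bigr). \tag{4}$$
In particular, no 1-exchange increases $w(T)$, so $T$ has maximum weight. Put $D=w(T)-w(T^*)$ and
$$X=S^*\cap L(T),\qquad Y=\{v\in L^*:d_T(v)=3\},\qquad Y'=\{v\in L^*:d_T(v)\ge4\}.$$
Then $S^*\setminus H=X$ and $H\cap L^*=Y\cup Y'$. By (1), $\sum_{x\in X}(d^*(x)-2)\le k-|S^*\setminus X|$. So (4), applied to $Z=T^*$, gives
$$\ell(T)\ge D+|S^*|-|X|-|Y|-|Y'|. \tag{5}$$
It remains to bound $D$ from below.

**Step 2: local optimality also constrains distant trees.** For $x\in X$, choose a set $C_x$ of three edges of $T^*$ at $x$. For $y\in Y$, let $C_y$ be the set of edges of $T\setminus T^*$ at $y$; it has at most three edges.

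A tree $Z$ between $T$ and $T^*$ *serves* $x\in X$ if $C_x\subseteq Z$. It *serves* $y\in Y$ if $C_y\cap Z=\emptyset$. A served $x$ has degree at least 3 in $Z$, and a served $y$ is a leaf of $Z$. Thus each served vertex contributes at least 1 to $\beta(Z)$.

We claim that
$$w(T)-w(Z)\ge|U|\quad\text{whenever $Z$ serves all of $U\subseteq X\cup Y$ and }|U|\le320. \tag{6}$$
Indeed, apply Lemma 3 with $C=\bigcup_{u\in U}C_u$. The resulting tree $Z'$ lies between $T$ and $T^*$, serves $U$, and arises from $T$ by a 960-exchange. Hence $\ell(Z')\le\ell(T)$, and (4) gives
$$|U|\le\beta(Z')\le w(T)-w(Z')\le w(T)-w(Z).$$

**Step 3: making the free exchanges.** Among the trees between $T$ and $T^*$ of weight $w(T)$, choose $T'$ with $|T'\cap T^*|$ maximum. Put $R=T'\setminus T^*$ and $N=T^*\setminus T'$, so that $D=w(R)-w(N)$.

Apply Lemma 1 to $T',T^*$ with singleton parts. Each resulting tree is between $T$ and $T^*$ and shares more edges with $T^*$ than $T'$ does. Its weight, an integer, is therefore at most $w(T)-1$. The weight losses sum to $D$, so
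$$|N|\le D. \tag{7}$$

By (6), $T'$ serves no vertex. Hence $|C_x\cap N|\ge1$ for $x\in X$, and $|C_y\cap R|\ge1$ for $y\in Y$. Let $X_1\subseteq X$ and $Y_1\subseteq Y$ be the sets where equality holds. Since $Y\subseteq H$ and $X\cap H=\emptyset$, counting ends of edges gives
$$w(R)\ge2|Y|-|Y_1|,\qquad w(N)\le2|N|-\bigl(2|X|-|X_1|\bigr).$$
Together with (7), this yields
$$3D\ge2|X|+2|Y|-|X_1|-|Y_1|. \tag{8}$$

**Step 4: two partitions.** Apply Lemma 2 with $t=40$ to $\bigcup_{x\in X}(C_x\cap N)$, a forest with at most $3|X|$ edges. Make the other edges of $N$ singleton parts. Lemma 1 gives trees $Z_i=(T'\setminus A_i)\cup B_i$ between $T$ and $T^*$, with $|A_i|=|B_i|\le80$ and
$$\sum_i\bigl(w(T)-w(Z_i)\bigr)=D.$$

Because $T'$ serves no vertex, every vertex served by $Z_i$ is an end of an edge in $A_i\cup B_i$. There are at most 320 such vertices, so (6) applies to each $Z_i$.

For all but at most $3|X|/40$ vertices $x\in X$, the set $C_x\cap N$ lies in a single part $B_i$, and then $Z_i$ serves $x$. Each $y\in Y_1$ is served by the tree $Z_i$ for which $A_i$ contains the unique edge of $C_y\cap R$. Summing (6) gives
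$$D\ge\tfrac{37}{40}|X|+|Y_1|. \tag{9}$$

Now partition $R$ instead. Apply Lemma 2 to $\bigcup_{y\in Y}(C_y\cap R)$, add singletons, and use the other direction of Lemma 1. The resulting trees serve all but at most $3|Y|/40$ vertices of $Y$, and every vertex of $X_1$. Hence
$$D\ge\tfrac{37}{40}|Y|+|X_1|. \tag{10}$$

Add (8), (9) and (10). Since $|X|,|Y|\le k$, we get $5D\ge3|X|+3|Y|-0.15k$. By (5),
$$5\ell(T)+0.15k\ \ge\ 5|S^*|-2|X|-2|Y|-5|Y'|\ =\ J(T)-5k.\qquad∎$$

## 5. Choosing the potential

Fix $\theta\in[0,1/2500]$. This will be the weight given to Lemma 5; for part 1 of the theorem, $\theta=0$. Set
$$a=7-14\theta+34\theta^2,$$
so that $6.9\le a\le7-5\theta$.

For a guess $q\in[0,1]$, put $z=(1-q)/q$ when $q>0$. Define $b,c$ as follows.

| Range | $b$ | $c$ |
|---|---|---|
| $q\le1/3$ | $0$ | $0$ |
| $1/3<q\le2/3$ | $\max\{5\theta,\ 2-\tfrac32\theta-(1+\tfrac52\theta)z\}$ | $0$ |
| $q>2/3$ | $2-z/2$ | $1-2z$ |

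In every case $0\le c\le b\le2$ and $c\le1$, so (3) holds. Define $P_q(d)$ and $Q_q(d)$ by the next table.

| | $d=1$ | $d=2$ | $d=3$ | $d=4$ | $d\ge5$ |
|---|---|---|---|---|---|
| $P_q$ | $a+5\theta$ | $a+5\theta$ | $2b+3\theta$ | $3c$ | $0$ |
| $Q_q$ | $\min(0,3\theta-b-c)$ | $\min(0,5\theta-b-c)$ | $\min(b,5\theta-c)$ | $0$ | $0$ |

These numbers can be computed without knowing $T^*$. Suppose that $(b_v,c_v)$ is obtained from $q$. Comparing the tables shows that
$$I_v(d)+\theta J_v(d)\ \ge\ \begin{cases}P_q(d)&\text{if }v\in L^*,\\ Q_q(d)&\text{if }v\notin L^*.\end{cases} \tag{11}$$
Also $0\le P_q(d)-Q_q(d)\le10$.

**Lemma 6.** For all $q\in[0,1]$ and all integers $d\ge1$,
$$qP_q(d)+(1-q)Q_q(d)+2(d-2)^++\theta[d=1]\ \ge\ 6q.$$

*Proof.* If $q\le1/3$, then $Q_q\equiv0$ and $P_q\ge0$. For $d\le2$ use $a\ge6$, and for $d\ge3$ use $2\ge6q$.

Otherwise divide by $q$. We must show that
$$E_d:=P_q(d)+zQ_q(d)+(1+z)\bigl(2(d-2)^++\theta[d=1]\bigr)\ge6.$$

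*Case $q>2/3$, so $0\le z<1/2$.*

- For $d\le2$: $E_d\ge a-z(3-\tfrac52z)\ge a-\tfrac9{10}\ge6$.
- For $d=3$: $E_3\ge2b-zc+2(1+z)=6+z(1-c)\ge6$.
- For $d=4$: $E_4=3c+4(1+z)=7-2z\ge6$.
- For $d\ge5$: $E_d\ge6(1+z)\ge6$.

*Case $1/3<q\le2/3$, so $1/2\le z<2$.* For $d\ge4$ we have $E_d\ge4(1+z)\ge6$. Since $c=0$ and $b\ge5\theta$, the other three values are
$$E_1=a+6\theta-z(b-4\theta),\qquad E_2=a+5\theta-z(b-5\theta),$$
$$E_3=2b+3\theta+5\theta z+2(1+z).$$
The definition of $b$ gives $E_3\ge6$. If $b=5\theta$, then $E_1,E_2\ge a\ge6$.

Otherwise we use the following inequality, valid for all real $\xi$ and all $\zeta\ge0$:
$$z\bigl(2-2\xi-(1+\zeta)z\bigr)\le\frac{(1-\xi)^2}{1+\zeta}=1-2\xi-\zeta+\frac{(\xi+\zeta)^2}{1+\zeta}.$$
Take $\zeta=5\theta/2$, and take $\xi=11\theta/4$ and $\xi=13\theta/4$ in turn. This gives
$$z(b-4\theta)\le1-8\theta+34\theta^2,\qquad z(b-5\theta)\le1-9\theta+34\theta^2.$$
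By the definition of $a$, both $E_1$ and $E_2$ are at least 6. ∎

## 6. The algorithm

The parameters are an integer $t\ge1$ and $\theta\in\{0,1/2500\}$. Put $\eta=1/(20n)$ and $M=\eta^{-2}=400n^2$. Start with $q_v=0$ for every vertex, and repeat the following round $M$ times.

1. Obtain $(b_v,c_v)$ from $q_v$ as in Section 5. These numbers define $\Phi$.
2. Starting from any spanning tree, make $2t$-exchanges that increase $\Phi$ by more than $1/n$ until none exists. Call the result $T$.
3. If $\theta=0$, let $\widehat T=T$. Otherwise, starting from $T$, make 960-exchanges that increase the number of leaves until none exists, and call the result $\widehat T$.
4. For every $v$, put
$$g_v=P_{q_v}(d_T(v))-Q_{q_v}(d_T(v))-6.$$
Replace $q_v$ by $q_v-\eta g_v$, clipped to $[0,1]$ and then rounded down to a multiple of $\eta^2$.

Output the tree $\widehat T$ with the most leaves over all rounds. Let $\mathrm{ALG}$ be its number of leaves.

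**Running time.** Since $0\le\Phi\le10n$, step 2 makes at most $10n^2$ exchanges. Each is found by enumeration in time $n^{O(t)}$. Step 3 makes at most $n$ exchanges, each found in polynomial time. The numbers $q_v,b_v,c_v$ are rationals with $O(\log n)$ bits. The total time is $n^{O(t)}$.

### Proof of the theorem

For one round, write $d_v=d_T(v)$ and let $q$ be the vector of guesses at the start of the round. Define an affine function of $p\in[0,1]^V$ by
$$h(p)=\sum_v\Bigl(p_v\bigl(P_{q_v}(d_v)-6\bigr)+(1-p_v)Q_{q_v}(d_v)+2(d_v-2)^++\theta[d_v=1]\Bigr).$$
Its gradient is $g$, and $|g_v|\le6$. Lemma 6 gives $h(q)\ge0$. Let $p^*$ be the indicator vector of $L^*$.

**An upper bound on $h(p^*)$ in every round.** Let $\gamma=\ell(\widehat T)-\ell(T)\ge0$. If $\theta>0$, step 3 makes at most $\gamma$ exchanges, and each changes the degrees of at most $4\cdot960$ vertices. All values $J_v(d)$ lie in $[0,5]$. Lemma 5, applied to $\widehat T$, therefore gives
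$$J(T)\le J(\widehat T)+19200\gamma\le5\ell(T)+19205\gamma+5.15k.$$
If $\theta=0$, this bound is not needed. By (11), (1) and Lemma 4,
$$\begin{aligned}
h(p^*)&\le\sum_vI_v(d_v)+\theta J(T)-6k+2(\ell(T)-2)+\theta\ell(T)\\
&\le(a+2+6\theta)\,\ell(T)+19205\,\theta\gamma-\Bigl(6-5.15\theta-\frac{30}{t}\Bigr)k-3.
\end{aligned}$$
Put $\rho=a+2+6\theta=9-8\theta+34\theta^2$. We have $19205\,\theta<8<\rho$ and $\ell(T)+\gamma\le\mathrm{ALG}$. Hence
$$h(p^*)\le\rho\cdot\mathrm{ALG}-\Bigl(6-5.15\theta-\frac{30}{t}\Bigr)k-3. \tag{12}$$

**A lower bound on $h(p^*)$ on average.** Let $q'_v$ be the updated guess. Clipping does not increase the distance to $p_v^*$. Rounding changes the squared distance by at most $2\eta^2$. Since $g_v^2\le36$,
$$(q'_v-p_v^*)^2\le(q_v-p_v^*)^2-2\eta g_v(q_v-p_v^*)+38\eta^2.$$
Sum this over the $M$ rounds. The squared distances telescope, so the average of $g_v(q_v-p_v^*)$ is at most
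$$\frac1{2\eta M}+19\eta=19.5\,\eta<\frac1n.$$
Summing over $v$, the average of $h(q)-h(p^*)$ is at most 1. Since $h(q)\ge0$ in every round, some round has $h(p^*)\ge-1$. For that round, (12) gives
$$\bigl(9-8\theta+34\theta^2\bigr)\,\mathrm{ALG}\ \ge\ \Bigl(6-5.15\theta-\frac{30}{t}\Bigr)k. \tag{13}$$

**Part 1.** Take $\theta=0$ and $t=5+\lceil 8/\varepsilon\rceil$. Then (13) gives
$$\frac{k}{\mathrm{ALG}}\le\frac32\cdot\frac{t}{t-5}\le\frac32+\varepsilon.$$

**Part 2.** Take $\theta=1/2500$ and $t=10^7$. Then (13) gives
$$\frac{k}{\mathrm{ALG}}\le\frac{8.99680544}{5.997937}<1.49999.\qquad∎$$

## 7. Two further consequences

**Plain local search.** Lu and Ravi [14] obtained their ratios 5 and 3 by local search, and suggested a trade-off between the size of the exchanges and the ratio. Lemma 4 gives such a trade-off.

Take $a=7$ and $b_v=c_v=0$, so that $\Phi=7\ell$. If no $2t$-exchange increases $\ell(T)$, the lemma yields
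$$7(k-|S(T)|)\le7\ell(T)+30k/t+1.$$
Since $|S(T)|\le\ell(T)-2$, we get $(7-30/t)k\le14\,\ell(T)$. Every such local optimum is thus a $(2+O(1/t))$-approximation.

**Constrained trees.** The proofs use only degree counting, Lemma 2, and exchange properties valid in every matroid. The theorem therefore holds within any family of spanning trees that forms the bases of a matroid, given one member and a polynomial-time membership test. For example, with arbitrary edge costs, one can find in polynomial time a *minimum-cost* spanning tree whose number of leaves is within a factor 1.49999 of the maximum over all minimum-cost spanning trees.
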